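\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\Lp}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Survival asymptotics and limiting distributions in continuous time for Lorentz gases with large holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
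\maketitle

\begin{abstract}
We study the billiard flow of a planar periodic Lorentz gas with finite horizon from which particles escape through a hole of any size. We assume that the escape rate $\gamma$ is smaller than the least rate of expansion along surviving trajectories. We prove that the probability of surviving until time $t$ is $e^{-\gamma t}(P(t)+O(e^{-\delta t}))$ for a nonzero polynomial $P$, and that the same expansion holds for H\"older observables. Every positive H\"older density, conditioned on survival, converges to a conditionally invariant measure. No transitivity or aperiodicity is required. For small holes the assumption is automatic, $P$ is constant, the limit is independent of the initial density, and the convergence is exponential. For these tables this answers the question of Pianigiani and Yorke in continuous time, where it was posed. We also obtain an exponentially mixing invariant measure on the surviving trajectories which satisfies the escape rate formula.

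The proof combines a first return tower, whose tails decay faster than the surviving mass, with a fractal uncertainty principle.
\end{abstract}

\section{Introduction}

Pianigiani and Yorke \cite{PY} introduced open dynamical systems by imagining a ball placed at random on a chaotic billiard table with a hole. How likely is the ball to be still on the table at time $t$? If it is, does its distribution settle down as $t\to\infty$, and does the limit remember how the ball was started? They went on to study these questions for expanding maps.

Bruin, Demers and Melbourne \cite{BDM} answered them for Young towers with holes, and hence for Collet--Eckmann maps. Demers, Wright and Young \cite{DWY1,DWY2} extended that approach to the collision map of the periodic Lorentz gas; see also \cite{De,Ca}. These results have two limitations.

First, the hole is small, so that the open system is a perturbation of the closed one. For larger holes there are bounds on escape rates and generic variational principles \cite{DW}, and convergence results when the hole is opened only at widely separated times \cite{DL1}. The survey \cite[Section 5.6.1]{DL2} notes the lack of satisfactory results for large holes.

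Second, time is counted in collisions. The passage to physical time is difficult even without a hole. After the superpolynomial and stretched exponential bounds of \cite{Me,Ch}, exponential mixing of the closed flow was proved by Baladi, Demers and Liverani \cite{BDL}. For open billiard flows, the exponential estimates we know of \cite{St} assume a non-eclipsing condition, which keeps the surviving trajectories away from tangencies and gives a finite Markov partition.

This paper removes both limitations. The smallness of the hole is replaced by the inequality $\gamma<\chi$ between the escape rate and the least expansion rate of surviving trajectories. This inequality cannot be dropped (Remark~\ref{rem}). Under it we prove:
\begin{enumerate}
\item an expansion of survival integrals with an exponentially small remainder, and the existence of limiting distributions (Theorem~\ref{main});
\item exponential convergence to a unique limit when the hole is small (Theorem~\ref{small});
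\item the escape rate formula for an exponentially mixing invariant measure of the flow (Theorem~\ref{equil}).
\end{enumerate}
For a map, a large hole can make the surviving dynamics periodic and prevent convergence. Theorem~\ref{main} shows that this does not happen for the flow when $\gamma<\chi$.

The proof has two parts. In the first we cut each orbit at the times where its past and future can be exchanged with those of neighboring orbits. This gives a first return tower whose tails, among surviving orbits, decay faster than $e^{-\gamma t}$. The margins around the singularities come from Young \cite{Y}, and the cutting is analogous to Ornstein--Zernike decompositions \cite{CIV}. The comparison of tails with the escape rate appears in \cite{DT}, and the use of a pressure gap against linear complexity follows \cite{BD1,BD2}.

The second part is an estimate of Dolgopyat type \cite{Do} on the tower. As in Liverani \cite{Li}, the contact structure makes the phase almost bilinear on small boxes. The surviving mass is fractal, so cancellation comes from a fractal uncertainty principle. Ours is a version of that of Dyatlov and Jin \cite{DJ} for measures that are spread out only at most scales; compare Khalil \cite{Kh}. We give a short proof by a cluster expansion. The reduction of flow correlations to transfer operators is standard, see for instance \cite{BBM}.

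Section~\ref{results} contains the statements. Section~\ref{conv} proves convergence on a tower, Section~\ref{appl} provides the towers, and Section~\ref{eq} treats the invariant measure.

\section{Setting and Statement of Results}\label{results}

\subsection{The Lorentz Gas}

Let $Q$ be the complement in $\mathbb T^2$ of finitely many open convex scatterers with disjoint closures and $C^3$ boundaries of positive curvature. We assume that the horizon is finite: no trajectory makes only tangential collisions. The flow $\Phi_t$ on $\Omega=Q\times S^1$ preserves the normalized volume $\fm$. The collision map $T$ acts on $M=\partial Q\times[-\pi/2,\pi/2]$, with coordinates $(q,\vf)$, and preserves the probability $\mu$ proportional to $\cos\vf\,dq\,d\vf$. The flight time $\tau$ lies in $[\tau_{\min},\tau_{\max}]\subset(0,\infty)$. Put $\tau_n=\sum_{j<n}\tau\circ T^j$ and $J_n=\|DT^n\|$.

The letters $C,c$ denote positive constants whose values may change, and $a\asymp b$ means $ca\le b\le Ca$.

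\subsubsection{Introduction of Holes}

A \emph{hole} $H\subset Q$ is a finite union of open arcs of $\partial Q$ and of open convex domains. The domains have $C^3$ boundaries of positive curvature, and their closures are disjoint from each other and from $\partial Q$. A particle is removed when it meets $H$.

Let $\Omega^t$ be the set of points surviving until time $t$. Let $M^n$ be the set of points where $T^n$ is differentiable and whose first $n$ flights miss $H$; a flight includes its final collision but not its initial one. Define
\[
\gamma=\liminf_{t\to\infty}-\frac1t\log\fm(\Omega^t),\qquad
\chi=\liminf_{n\to\infty}\ \inf_{M^n}\frac{\log J_n}{\tau_n}.
\]
Since $\tau$ is bounded above and below,
\begin{equation}\label{sum}
\sum_n\int_{M^n}e^{\beta\tau_n}\,d\mu<\infty\qquad\text{for every }\beta<\gamma .
\end{equation}
Our assumption on the hole is

\medskip\noindent{\bf(H)}\qquad $\gamma<\chi$.

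\subsection{Main Results}

Write $\rho_{f,g}(t)=\int_{\Omega^t}f\cdot g\circ\Phi_t\,d\fm$. For $f>0$, let $\mu^f_t$ be the distribution at time $t$ conditioned on survival, so that $\mu^f_t(g)=\rho_{f,g}(t)/\rho_{f,1}(t)$. Fix $\alpha\in(0,1]$.

\begin{theorem}\label{main}
Assume (H). There are $C,\delta>0$, an integer $d\ge0$ and bounded bilinear forms $B_0,\dots,B_d$ on $C^\alpha(\Omega)$, with $B_d(1,1)>0$, such that for all $f,g\in C^\alpha(\Omega)$ and $t\geq0$,
\begin{equation}\label{expansion}
\Big|e^{\gamma t}\rho_{f,g}(t)-\sum_{j=0}^dB_j(f,g)\,t^j\Big|\le C|f|_{C^\alpha}|g|_{C^\alpha}e^{-\delta t}.
\end{equation}
If $f>0$, then $\mu_t^f$ converges weakly to a probability $\mu^f_\infty$ which is conditionally invariant:
\[
\mu^f_\infty(\Omega^t\cap\Phi_t^{-1}E)=e^{-\gamma t}\mu_\infty^f(E)\quad\text{for all $t\ge0$ and Borel sets $E$.}
\]
\end{theorem}

\begin{theorem}\label{small}
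Let $q_0\in Q$. Let $H$ be one arc if $q_0\in\partial Q$, and one convex domain otherwise, contained in a sufficiently small neighborhood of $q_0$. Then (H) holds, $d=0$, and $\mu_\infty^f=\mu_H$ does not depend on $f$. In particular, for positive $f\in C^\alpha(\Omega)$ there are $c_f,C_f>0$ with
\[
\rho_{f,1}(t)=c_fe^{-\gamma t}\big(1+O(e^{-\delta t})\big),\qquad
|\mu^f_t(g)-\mu_H(g)|\le C_f|g|_{C^\alpha}e^{-\delta t}.
\]
\end{theorem}

\begin{remark}\label{rem}
{\rm Uniform hyperbolicity bounds $\chi$ below independently of $H$. So (H) holds for every hole, of whatever size, whose escape rate is below a constant of the table.

Some assumption is needed. If $H$ leaves only a small neighborhood of one periodic orbit, then $\gamma=\chi$. Take $f,g\ge0$ supported near a short piece of that orbit and positive on it. Then $e^{\gamma t}\rho_{f,g}(t)$ vanishes along one sequence of times and is bounded below along another, so \eqref{expansion} fails.

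A large hole may split the surviving dynamics into several pieces. For that reason Theorem~\ref{main} does not assert that $d=0$ or that the limit is independent of $f$. Both hold when there is a single dominant component in the sense of Section~\ref{transfer}.}
\end{remark}

\begin{theorem}\label{equil}
Assume (H). There is an ergodic $\Phi_t$-invariant probability $\nu_H$, carried by trajectories that never meet $H$, whose entropy and positive Lyapunov exponent satisfy
\[
\gamma=\lambda^+(\nu_H)-h(\nu_H).
\]
The flow has exponential decay of correlations for $\nu_H$ on $C^\alpha(\Omega)$.
\end{theorem}

\subsection{Standard Estimates}

Unstable curves in $M$ are increasing and stable curves are decreasing, with slopes in the usual invariant cones. Consider the points whose flight is tangent to a scatterer or to a domain of $H$, or ends at an endpoint of an arc of $H$. Apart from $\partial M$, they form finitely many decreasing arcs. Prolong these arcs horizontally, and add $\partial M$ and finitely many vertical segments. We obtain a set $\cS$ such that $M\setminus\cS$ has finitely many components, called \emph{cells}, and an unstable curve meets each cell in a connected set.

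An unstable curve crosses $\cS$ a bounded number of times. Its intersection with the $\ve$-neighborhood of $\cS$ is covered by $C$ arcs of length $C\ve$. The \emph{itinerary} of a point is the sequence of cells visited by its orbit.

We use the following facts about the closed billiard \cite[Chapters 4 and 5]{CM}. See also \cite[Sections 3 and 5]{BD1} for itineraries and (B2), and \cite[Section 2.1]{BD2} for the computation giving (B4).

\begin{enumerate}
\item[\bf(B1)] There is $\lambda>1$ such that $T^n$ expands unstable curves by a factor $\asymp J_n\ge c\lambda^n$, and $T^{-n}$ expands stable curves likewise. Also $J_{n+k}\asymp J_n\cdot J_k\circ T^n$ and $J_1\asymp1/\cos\vf\circ T$. Stable and unstable curves have bounded length and are uniformly transverse. Stable and unstable manifolds have bounded curvature. Points with the same itinerary at times $|j|\le k$ are at distance $O(\lambda^{-k})$.

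\item[\bf(B2)] For each $N$ there is $\delta_N>0$ such that the singularities of $T^N$ cut an unstable curve shorter than $\delta_N$ into at most $CN$ pieces.

\item[\bf(B3)] If $d(T^jp,\cS)\ge\ve\lambda^{-j/2}$ for all $j\ge0$, then the stable manifold of $p$ extends a distance $c\ve$ on both sides, and the points of this arc share the forward itinerary of $p$. The same holds for backward orbits and unstable manifolds.

\item[\bf(B4)] The functions $\log(J^sT/\cos\vf)$ and $\log(J^uT\cdot\cos\vf\circ T)$, where $J^s,J^u$ are the stable and unstable Jacobians, are bounded. For some $\theta<1$ they vary by $O(\theta^k)$ among points with the same itinerary at times $|j|\le k$. Hence, if $p,p'$ have the same itinerary at times $0,\dots,n$, then
$J_n(p)/J_n(p')\asymp\prod_{j=1}^n\cos\vf(T^jp')/\cos\vf(T^jp)$.

\item[\bf(B5)] The conditional measures of $\mu$ on stable manifolds have densities whose ratio at $p,p'$ is $\lim_nJ^sT^n(p)/J^sT^n(p')$. The holonomy $p\mapsto p'$ between stable manifolds along unstable manifolds is absolutely continuous, with Jacobian $\lim_nJ^sT^{-n}(p)/J^sT^{-n}(p')$.
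\end{enumerate}
Finally, the first variation of length gives, for $\fa=\sin\vf\,dq$ and a suitable orientation,
\begin{equation}\label{action}
d\tau=T^*\fa-\fa .
\end{equation}

\subsection{Young Towers}

Take a directed graph with finitely many vertices and a countable set $\A$ of edges. Let $\Sigma$ be the space of bi-infinite paths, with shift $\sigma$. Write $x=(x^-,x^+)$, where $x^+=(x_0,x_1,\dots)$. The paths for which $x_0$ starts at the vertex $v$ form a product $\Sigma_v=\Sigma_v^-\times\Sigma^+_v$. For a finite path $w$, let $[w]$ be the set of $x$ whose future begins with $w$.

A \emph{tower} consists of such a graph, a function $R:\A\to\{1,2,\dots\}$, a $\sigma$-invariant probability $m$, and a map $\pi:\Sigma\to M$ with $\pi\sigma x=T^{R(x_0)}\pi x$. Extend $R$ additively to paths. Put $r(x)=\tau_{R(x_0)}(\pi x)$, and let $r_n$ be its Birkhoff sums. We require that the normalized suspension of $m$ under $r$ projects to $\fm$ by $(x,t)\mapsto\Phi_t\pi x$, and that the following hold.

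\begin{enumerate}
\item[\bf(P1)] \emph{Product structure.} We have $\cos\vf\ge c$ on $\pi\Sigma$. The points $\pi x,\pi y$ are joined by an arc of unstable manifold if $x^-=y^-$, and by an arc of stable manifold if $x^+=y^+$. Each finite path $w$ has a \emph{size} $|w|$ with $J_{R(w)}\asymp|w|^{-1}$ on $\pi[w]$. If $x,y\in[w]$ are joined in this way and $w$ has $n$ edges, then $T^{R(w)}$ maps their arc smoothly onto the arc of $\sigma^nx,\sigma^ny$. It multiplies the length by a factor $\asymp|w|^{-1}$ in the unstable case and $\asymp|w|$ in the stable case.

\item[\bf(P2)] \emph{Gibbs property.} We have $m[w]\asymp|w|$. The conditional laws of the past, given two futures that start at the same vertex and share $N\ge0$ edges, have density ratio $e^{O(\theta^N)}$, for some $\theta<1$.

\item[\bf(P3)] \emph{Counting.} We have $\#\{a\in\A:R(a)=n\}\le C^n$, and $\pi$ is injective on periodic paths.

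\item[\bf(P4)] \emph{The hole is respected.} For $0\le j<R(a)$, either all or none of the flights issuing from $T^j\pi[a]$ meet $H$. The first and last times at which they do so are uniformly $\frac12$-H\"older functions of the flight.

\item[\bf(P5)] \emph{Tails.} For some $\gamma'>\gamma$, the points of the suspension that meet neither $H$ nor the base $\Sigma\times\{0\}$ during $[0,t]$ have measure $O(e^{-\gamma't})$.
\end{enumerate}
The empty path has size $1$. By (B1), $|ww'|\asymp|w||w'|$, and $|w|\le C\lambda^{-n}$ if $w$ has $n$ edges. Theorem~\ref{main} follows from the next two propositions.

\begin{proposition}\label{tower}
Assume (H), and suppose there is a tower satisfying (P1)--(P5). Then the conclusions of Theorem~\ref{main} hold. If the graph has one vertex, then $d=0$ and $B_0$ has rank one.
\end{proposition}

\begin{proposition}\label{exists}
Under (H) there is a tower satisfying (P1)--(P5) in which $\pi$ is injective and $R$ is the first return time to $\pi\Sigma$.
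\end{proposition}

\section{Convergence Properties on the Tower}\label{conv}

In this section we prove Proposition~\ref{tower}. We allow $\theta<1$ to increase finitely many times.

\subsection{Transfer Operator}\label{transfer}

Suppose $x_i=y_i$ for $|i|\le N$. Join $\pi x$ to $\pi y$ by an unstable and a stable arc through $\pi(x^-,y^+)$. By (P1) and (B1), the first $R(x_0)$ images of these arcs have length $O(\lambda^{-N})$. By \eqref{action}, the variation of $\tau_j$ along an arc is at most its length plus that of its $j$th image. Therefore
\begin{equation}\label{close}
d(T^j\pi x,T^j\pi y)+|\tau_j(\pi x)-\tau_j(\pi y)|\le C\lambda^{-N},\qquad 0\le j\le R(x_0).
\end{equation}

Fix a reference path $o$ in each $\Sigma_v$. Let $\psi(x)$ be the integral of $\fa$ along the stable arc from $\pi(o^-,x^+)$ to $\pi x$. By \eqref{action},
\[
\psi(x)=\sum_{n\ge0}\big[r(\sigma^n(o^-,x^+))-r(\sigma^nx)\big].
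\]
Thus $\psi$ is bounded, it varies by $O(\theta^N)$ among paths agreeing for $|i|\le N$, and $\bar r=r+\psi-\psi\circ\sigma$ depends only on $x^+$.

Let $\A_0$ be the set of edges whose flights all miss $H$. Let $t^+(x)$ be the smaller of $r(x)$ and the first positive time at which the trajectory of $\pi x$ meets $H$. Let $t^-(x)$ be the smaller of $r(\sigma^{-1}x)$ and the time since that trajectory was last in $H$. Put
\[
h(a)=1+\sup_{x\in[a]}\max\{t^+(x),t^-(\sigma x)\}.
\]
By (P4) and \eqref{close}, these two times vary by $O(1)$ on $[a]$. So (P5) gives, after decreasing $\gamma'>\gamma$,
\begin{equation}\label{tail}
\sum_{a\in\A}m[a]\,e^{\gamma'h(a)}<\infty .
\end{equation}

Give each $\Sigma_v^+$ the metric $\theta^N$, where $N$ is the number of common initial edges. Let $\B$ be the space of bounded Lipschitz functions on their disjoint union. Let $G(ax^+)$ be the conditional probability that $x_{-1}=a$ given $x^+$, and set
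\[
\Lp_s\phi(x^+)=\sum_{a\in\A_0}G(ax^+)e^{-s\bar r(ax^+)}\phi(ax^+).
\]
By \eqref{tail} this is an analytic family of operators on $\B$ for $\Re s>-\gamma'$. Differencing the sum term by term gives, locally uniformly in $\Re s$,
\begin{equation}\label{LY}
\Lip(\Lp_s^n\phi)\le C|\Lp^n_{\Re s}1|_\infty\big((1+|s|)|\phi|_\infty+\theta^n\Lip\phi\big).
\end{equation}

Order the strongly connected components $\cC$ of the graph with edge set $\A_0$ so that $\Lp_s$ is block triangular, with diagonal blocks $\Lp_s^{\cC}$. For real $s$, the Ruelle--Perron--Frobenius theorem applies to each nonzero block; see \cite[Chapter 2]{MU}, applied to the cyclic classes, and compare \cite[Proposition 2.4]{BDM}. It gives quasi-compactness and a simple leading eigenvalue, with an eigenfunction bounded away from $0$ and $\infty$. The theorem is usually stated on the paths that stay in $\cC$. Allowing arbitrary futures changes nothing: by \eqref{LY}, on functions vanishing on those paths the spectral radius is smaller by a factor $\theta$.

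Since $\pi_*m\le C\mu$, \eqref{sum} shows that every $\Lp^{\cC}_{-\gamma}$ has spectral radius at most $1$. Call $\cC$ \emph{dominant} if it equals $1$.

Fix a dominant $\cC$, with eigenfunction $\phi_{\cC}$, and put $\cP_s\phi=\phi_{\cC}^{-1}\Lp^{\cC}_{s-\gamma}(\phi_{\cC}\phi)$. Then $\cP_0$ is the transfer operator of an ergodic invariant probability $\nu$ on the paths in $\cC$. Its conditional laws satisfy the ratio bound of (P2), and
\begin{equation}\label{gibbs}
\nu[w]\asymp|w|\,e^{\gamma r_n(x)}\qquad(x\in[w],\ w\text{ a path of $n$ edges in }\cC).
\end{equation}
Let $\nu_v$ be $\nu$ conditioned on $\Sigma_v$. Exponential convergence on the cyclic classes gives, for real $\phi$,
\begin{equation}\label{mix}
\cP_0^n\phi\le\max_v\int\phi\,d\nu_v+C\theta^n\|\phi\|_{\B}.
\end{equation}
We need two further properties of $\cC$.

\medskip\noindent\emph{A moment bound.} For small $\kappa>0$,
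\begin{equation}\label{moment}
\sum_a\nu[a]\,|a|^{-\kappa}<\infty .
\end{equation}
Indeed, by (P2), (P3) and H\"older's inequality, the terms with $R(a)=n$ contribute at most
\[
C\cdot C^{\kappa n}\Big(\sum_{a\in\A_0,\,R(a)=n}m[a]e^{\gamma h(a)/(1-\kappa)}\Big)^{1-\kappa}.
\]
Since $h(a)\ge n\tau_{\min}$ for these edges, \eqref{tail} makes this exponentially small when $\kappa$ is small.

\medskip\noindent\emph{Branching.} The component $\cC$ is not a single cycle. Otherwise \eqref{gibbs} would give a surviving periodic orbit with exponent $\gamma<\chi$. So through each vertex of $\cC$ pass two distinct periodic paths $y,y'$ in $\cC$.

We have $\pi(y^-,y'^+)\ne\pi y$, since the distinct periodic points $\pi y,\pi y'$ are not forward asymptotic. Let $u,u'$ be the first $n$ edges of $y,y'$, where $n$ is a large common multiple of the periods. Two paths with a common past and with futures beginning with $uu$ and $uu'$ project, after $n$ shifts, close to $\pi y$ and $\pi(y^-,y'^+)$. By (P1) we conclude:
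\begin{equation}\label{branch}
\parbox{.85\textwidth}{Every future cylinder $[w]$ in $\cC$ contains two subcylinders, each of conditional probability at least $c$, whose projections are at distance at least $c|w|$ along any unstable manifold of the tower.}
\end{equation}
The same holds for past cylinders and stable manifolds, under any conditional law of the past.

\subsection{An Uncertainty Principle}

Fix $k\ge1$, $0<v_0\le1$ and $L\ge400/v_0^2$. Let $X$ be a real random variable on a space with $\sigma$-algebras $\X_0\subset\dots\subset\X_k$, where $\X_0$ is trivial and $\X_k$ is the full $\sigma$-algebra. For $i<k$, suppose that $\X_i$ is generated by a countable partition on whose atoms $X$ oscillates by at most $L^{-i}$. Call $i<k$ \emph{good} at a point if $\Var(X|\X_i)\ge v_0L^{-2i}$ there. Let $N_X$ be the number of good indices. Let $Y,\Y_j,N_Y$ be objects of the same kind on a second space.

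\begin{lemma}\label{fup}
Let $\beta=\pm L^{k-1}$, and let $\phi_1,\phi_2$ be functions on the two spaces, bounded by $1$. Under the product measure,
\[
|\bE(e^{i\beta XY}\phi_1\phi_2)|\le e^{-v_0^2k/48}+\bP(N_X<3k/4)+\bP(N_Y<3k/4).
\]
\end{lemma}

\begin{proof}
Absorbing factors into $\phi_1,\phi_2$, assume that $X,Y$ have mean zero. Put $X_i=\bE(X|\X_i)$ and $\xi_i=X_{i+1}-X_i$, and define $\eta_j$ from $Y$ in the same way. Then $|\xi_i|\le L^{-i}$, $|\eta_j|\le L^{-j}$, and
\[
XY=\sum_{j<k}X_{k-j}\eta_j+\sum_{i+j\ge k}\xi_i\eta_j .
\]
Let $\mathcal H_p=L^2(\X_{k-p}\otimes\Y_p)$. Suppose $p<q$ and $\Gamma$ is bounded and $\X_{k-p}\otimes\Y_q$-measurable. Define $K_{pq}[\Gamma]:\mathcal H_p\to\mathcal H_q$ as multiplication by $\Gamma$ followed by conditional expectation on $\X_{k-q}$ in the first variable. Then
\begin{equation}\label{compose}
\|K_{pq}[\Gamma]\|\le|\Gamma|_\infty,\qquad K_{qq'}[\Gamma']K_{pq}[\Gamma]=K_{pq'}[\Gamma\Gamma'].
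\end{equation}
We say that $K_{pq}$ occupies the steps $p,\dots,q-1$.

\medskip\noindent\emph{Step 1. The main terms.} Put $\zeta=v_0^2/12$. Let $a_j$ indicate that $k-1-j$ is good for $X$, and let $a_j'$ indicate that $j$ is good for $Y$. Set
\[
\Gamma_j=\exp\big(i\beta X_{k-j}\eta_j+\zeta(a_j+a'_j-1)\big).
\]
Then $|\Gamma_j|\le2$. We claim that $\|K_{j,j+1}[\Gamma_j]\|\le1$.

This operator is block diagonal over pairs of atoms of $\X_{k-1-j}$ and $\Y_j$. Only blocks with $a_j=a_j'=1$ need attention. Up to a unimodular function of the second variable, such a block is $e^\zeta$ times the integral operator $K$ with kernel $e^{i\beta\xi\eta}$, where $\xi=\xi_{k-1-j}$ and $\eta=\eta_j$. At a good index, $\Var(\xi_i|\X_i)\ge(v_0-L^{-2})L^{-2i}\ge\frac12v_0L^{-2i}$, and similarly for $\eta_j$. Let $\xi',\eta'$ be independent copies on the atoms. Since $|\beta(\xi-\xi')(\eta-\eta')|\le1$ and $\cos t\le1-t^2/3$ for $|t|\le1$,
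\[
\|K\|^4\le\operatorname{tr}(K^*K)^2=\bE\cos\big(\beta(\xi-\xi')(\eta-\eta')\big)\le1-v_0^2/3\le e^{-4\zeta}.
\]
This proves the claim.

\medskip\noindent\emph{Step 2. The remaining terms.} For $i+j\ge k$ let $\ve_{ij}=e^{i\beta\xi_i\eta_j}-1$. It is $\X_{i+1}\otimes\Y_{j+1}$-measurable, so we assign to it the steps $k-1-i,\dots,j$. Their number is $n_{ij}=i+j-k+2\ge2$, and $|\ve_{ij}|\le L^{1-n_{ij}}$. Expand
\[
\Gamma:=e^{i\beta XY}e^{\zeta(N_X+N_Y-k)}=\prod_j\Gamma_j\prod_{i+j\ge k}(1+\ve_{ij})
\]
as a sum over sets $E$ of pairs $(i,j)$.

Given $E$, split the steps assigned to its members into maximal intervals. Factor $K_{0k}$ accordingly using \eqref{compose}. Use the supremum bound on each interval, and Step 1 on every other step. The term indexed by $E$ then has norm at most $\prod_E2^{n_{ij}}L^{1-n_{ij}}$. Each value of $n_{ij}$ occurs at most $k$ times, so
\[
\|K_{0k}[\Gamma]\|\le\exp\Big(k\sum_{n\ge2}2^nL^{1-n}\Big)\le e^{8k/L}\le e^{\zeta k/4}.
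\]
Now $K_{0k}[\Gamma]$ is the integral operator with kernel $\Gamma$. Pair it with $\phi_1e^{-\zeta N_X}1_{\{N_X\ge3k/4\}}$ and $\phi_2e^{-\zeta N_Y}1_{\{N_Y\ge3k/4\}}$. The part of the expectation where $N_X,N_Y\ge3k/4$ is thus at most $e^{\zeta k/4-\zeta k/2}$, which proves the lemma.
\end{proof}

\subsection{Cancellation at High Frequencies}

We continue with a dominant component $\cC$. For $0<\ell<1$, let $w^+_\ell(x)$ be the shortest initial segment of $x^+$ of size at most $\ell$. Let $w^-_\ell(x)$ be the shortest final segment of $x^-$ of size at most $\ell$. In the next lemma, $\bP$ is either the law of the future under $\nu_v$ or a conditional law of the past, and $w_\ell$ is the corresponding segment.

\begin{lemma}\label{scales}
\begin{enumerate}
\item[(a)] For $A\ge1$, $\bP(|w_\ell|<\ell/A)\le CA^{-\kappa}$. This remains true conditionally on any segment at which we have not yet stopped.
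\item[(b)] Outside a set of probability $C\ell^{\kappa/2}$, the segment $w_\ell$ has at least $c\log(1/\ell)$ edges.
\item[(c)] There is $A$ such that, for all large $L$ and all $k,\ell$, the following holds outside a set of probability $e^{-k/8}$: at least $3k/4$ of the indices $0\le i<k$ satisfy $|w_{\ell L^{-i}}|\ge\ell L^{-i}/A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_n$ be the segment with $n$ edges. Given $u_n$, the next edge is $a$ with probability at most $C\nu[a]$. By \eqref{moment}, the conditional probability that $|u_{n+1}|<\ell/A$ is at most $CA^{-\kappa}(\ell/|u_n|)^\kappa$. Along any path, the sum of $(\ell/|u_n|)^\kappa$ over the times before stopping is bounded by a convergent geometric series. This proves (a). Part (b) follows from $\bE|u_n|^{-\kappa}\le C^n$ and Markov's inequality.

For (c), take $L>A$ with $\log L\ge2/\kappa$. Call $i$ \emph{fresh} if $i=0$ or $w_{\ell L^{-i}}\ne w_{\ell L^{-i+1}}$. This is known when we stop at level $i-1$. Put $O_i=\log(\ell L^{-i}/|w_{\ell L^{-i}}|)$. Let $Z_i=1+O_i/\log L$ if $i$ is fresh and $O_i>\log A$, and let $Z_i=0$ otherwise.

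A fresh index is followed by at most $O_i/\log L$ consecutive indices that are not fresh. So at most $\sum Z_i$ indices violate the inequality in (c). By (a), the conditional expectation of $e^{Z_i}$ given the previous levels is at most $1+CA^{-\kappa/2}$. Choose $A$ to make this at most $e^{1/8}$. Then $\bP(\sum Z_i>k/4)\le e^{-k/8}$.
\end{proof}

Define the phase
\[
\Psi(x)=\sum_{n\ge1}\big[\bar r(\sigma^{-n}x)-\bar r(\sigma^{-n}(x^-,o^+))\big].
\]
A \emph{box} is a set of paths in $\cC$ through $v$ on which $w^-_\ell$ and $w^+_\ell$ are constant. Call it \emph{regular} if both segments $w^\pm_{\sqrt\ell}$ have size at least $\ell^{3/4}$.

\begin{lemma}\label{bilinear}
Let $\ell$ be small and let $z$ belong to a regular box. Let $X(x^+)$ and $Y(x^-)$ be the signed lengths of the arcs from $\pi z$ to $\pi(z^-,x^+)$ and to $\pi(x^-,z^+)$. There is $c_z$ with $c\le|c_z|\le1$ such that, on the box,
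\[
\Psi(x)-\Psi(z^-,x^+)-\Psi(x^-,z^+)+\Psi(z)=c_zX(x^+)Y(x^-)+O(\ell^{9/4}).
\]
\end{lemma}

\begin{proof}
Summing \eqref{action} over negative times shows that the increment of $\Psi+\psi$ between two paths with the same past is the integral of $\fa$ along their unstable arc. The increment of $\psi$ between two paths with the same future is the integral along their stable arc. So the left side is, up to sign, the integral of $\fa$ around the quadrilateral with corners $\pi z$, $\pi(z^-,x^+)$, $\pi x$, $\pi(x^-,z^+)$. Its sides have length $O(\ell)$.

We show that opposite sides are almost parallel. By \eqref{branch} there is a future $y^+$ such that $\pi(z^-,y^+)$ is at distance $\ell'\asymp|w^+_{\sqrt\ell}|$ from $\pi z$. Thus $c\ell^{3/4}\le\ell'\le C\ell^{1/2}$. The points $\pi(x^-,z^+)$ and $\pi(x^-,y^+)$ are within $C\ell$ of $\pi z$ and $\pi(z^-,y^+)$ respectively. So the two unstable manifolds have chords of length $\asymp\ell'$ making an angle $O(\ell/\ell')$. As curvature is bounded, all tangents to the two unstable sides are within $O(\ell/\ell'+\ell')=O(\ell^{1/4})$ of the unit unstable vector $e^u$ at $\pi z$. Likewise, the tangents to the stable sides are within $O(\ell^{1/4})$ of $e^s$.

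Use linear coordinates $(\xi,\eta)$ centered at $\pi z$ with basis $e^u,e^s$. By Taylor's formula, $\fa$ is the sum of an exact form, of $d\fa_{\pi z}(e^u,e^s)\,\xi\,d\eta$, and of a term $O(\ell^2)$. The coefficient has modulus in $[c,1]$ by transversality and (P1).

The integral of $\xi\,d\eta$ is $O(\ell^{9/4})$ on both unstable sides and on the stable side through $\pi z$. On the last side $\xi=X+O(\ell^{5/4})$, and $\eta$ increases by $Y+O(\ell^{5/4})$. The lemma follows.
\end{proof}

For real $b$, let
\[
\Theta(b)=\max_v\ \sup_{|\phi_1|,|\phi_2|\le1}\Big|\int e^{-ib\Psi(x)}\phi_1(x^+)\phi_2(x^-)\,d\nu_v(x)\Big| .
\]

\begin{proposition}\label{theta}
There is $\ve>0$ with $\Theta(b)\le C|b|^{-\ve}$. Moreover $\Theta(b)<1$ for every $b\ne0$.
\end{proposition}

\begin{proof}
By (P1), $X$ and $Y$ oscillate by at most $C_0|w|$ on the cylinder of a segment $w$. Take $A$ from Lemma~\ref{scales}(c). By \eqref{branch}, the conditional variances of $c_zX/(C_0\ell)$ and $Y/(C_0\ell)$, given a segment of size at least $\ell L^{-i}/A$, are at least $v_0L^{-2i}$. Here $v_0$ depends on $A$ but not on $L$. Fix $L$ large enough for Lemmas~\ref{fup} and~\ref{scales}.

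For large $|b|$, define $k$ and $\ell$ by
\[
L^{k-1}\le|b|^{1/15}<L^k,\qquad C_0^2|b|\ell^2=L^{k-1}.
\]
Then $\ell\asymp|b|^{-7/15}$ and $|b|\ell^{9/4}\asymp|b|^{-1/20}$.

On each cylinder $[w^+_\ell]$, replace the conditional law of the past by its value at one fixed future in that cylinder. By the ratio bound and Lemma~\ref{scales}(b), this changes $\nu_v$ by $O(\ell^c)$ in total variation. Past and future are now independent within each box. By Lemma~\ref{scales}(a), the boxes that are not regular have total mass $O(\ell^{\kappa/4})$.

On a regular box, Lemma~\ref{bilinear} replaces $b\Psi$ by $bc_zXY$ plus functions of one variable, with error $O(|b|^{-1/20})$. Apply Lemma~\ref{fup} to $c_zX/(C_0\ell)$ and $Y/(C_0\ell)$, with the partitions defined by $w^\pm_{\ell L^{-i}}$. Averaging over boxes and using Lemma~\ref{scales}(c), we get
\[
\Theta(b)\le C\ell^c+C|b|^{-1/20}+e^{-v_0^2k/48}+2e^{-k/8}\le C|b|^{-\ve}.
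\]
For the last assertion, the supremum may be taken over unimodular $\phi_1,\phi_2$. Since $1-\cos nt\le n^2(1-\cos t)$, taking $n$th powers gives $1-\Theta(nb)\le n^2(1-\Theta(b))$. Let $n$ be large.
\end{proof}

\subsection{Spectral Gap}

\begin{proposition}\label{resolvent}
There are $\delta,K>0$ such that $(I-\Lp_s)^{-1}$ is meromorphic near the strip $|\Re s+\gamma|\le\delta$, has no pole there except possibly $-\gamma$, and has norm $O(|s|^K)$ as $|\Im s|\to\infty$. If there is only one dominant component, the pole is simple and its residue has rank one.
\end{proposition}

\begin{proof}
Fix a dominant $\cC$ and put $\|\phi\|_b=|\phi|_\infty+\Lip\phi/(1+|b|)$. We have
\[
\cP^n_{ib}\phi(x^+)=\bE_\nu\big((e^{-ib\bar r_n}\phi)\circ\sigma^{-n}\,\big|\,x^+\big).
\]
Up to a function of $x^-$ and an error $O(\theta^n)$, the sum $\bar r_n\circ\sigma^{-n}$ equals $\Psi$. Also $\phi\circ\sigma^{-n}$ is within $\theta^n\Lip\phi$ of a function of $x^-$ bounded by $|\phi|_\infty$. Hence
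\[
\int|\cP^n_{ib}\phi|\,d\nu_v\le\Theta(b)|\phi|_\infty+C(1+|b|)\theta^n\|\phi\|_b .
\]
Apply \eqref{mix} to $|\cP^n_{ib}\phi|$ and use \eqref{LY}. This gives
\begin{equation}\label{matrix}
\begin{aligned}
|\cP^{2n}_{ib}\phi|_\infty&\le\Theta(b)|\phi|_\infty+C(1+|b|)\theta^n\|\phi\|_b,\\
\|\cP^{2n}_{ib}\phi\|_b&\le C|\phi|_\infty+C\theta^n\|\phi\|_b .
\end{aligned}
\end{equation}
For fixed $b\ne0$ and large $n$, the matrix of these inequalities has spectral radius less than $1$. So $I-\cP_s$ is invertible near $s=ib$. At $s=0$ the eigenvalue $1$ is simple and isolated, and its derivative is $-\int r\,d\nu\ne0$. So $(I-\cP_s)^{-1}$ has a simple pole there, with residue of rank one.

For large $|b|$, take $n=\lceil2\log|b|/|\log\theta|\rceil$ and apply \eqref{matrix} twice. With $N=4n$ and $\ve\le1$, Proposition~\ref{theta} gives $\|\cP^N_{ib'}\|_b\le C|b|^{-\ve}$ for $|b'-b|\le1$.

On a disc of small fixed radius about $ib$ we have $\|\cP_s\|_b\le C$ by \eqref{LY}. The function $\log\|\cP^N_s\|_b$ is therefore at most $C\log|b|$ on the disc, and at most $C-\ve\log|b|$ on its vertical diameter. It is subharmonic. By the two constants theorem on each half disc, there is $\delta>0$ such that $\|\cP^N_s\|_b\le\frac12$ when $\Im s=b$, $|\Re s|\le\delta$ and $|b|$ is large. Summing the Neumann series in blocks of length $N$ bounds $(I-\cP_s)^{-1}$ by a power of $|b|$. Compactness handles bounded $b$, after decreasing $\delta$.

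For a component that is not dominant, \eqref{LY} bounds $(I-\Lp_s^{\cC})^{-1}$ by $C(1+|s|)$ in a small strip. Finally, by triangularity, $(I-\Lp_s)^{-1}$ is a finite sum of products of these diagonal resolvents and of off-diagonal blocks. Each component occurs at most once in each product, and the off-diagonal blocks have norm $O(1+|s|)$. If only one component is dominant, the residue factors through its residue.
\end{proof}

\subsection{Survival Asymptotics}\label{asymp}

\begin{proof}[Proof of Proposition~\ref{tower}]
Let $f,g$ have $C^\alpha$ norm at most $1$. Decrease $\delta$ so that $\gamma+\delta<\gamma'$ and $|\Lp^n_{-\gamma-\delta}1|_\infty\le C\theta^{-n/2}$.

\medskip\noindent\emph{Step 1. Renewal.} Define
\[
U_x(t)=f(\Phi_{-t}\pi x)1_{[0,t^-(x))}(t),\qquad V_x(t)=g(\Phi_t\pi x)1_{[0,t^+(x))}(t).
\]
By (P5), trajectories that do not meet the base contribute $O(e^{-\gamma't})$ to $\rho_{f,g}(t)$. Split each of the others at its first and last visits to the base. Their contribution is $\rho(t)/\int r\,dm$, where
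\begin{equation}\label{renewal}
\rho(t)=\sum_{n\ge0}\int\prod_{i<n}1_{\A_0}(x_i)\;(U_x*V_{\sigma^nx})(t-r_n(x))\,dm(x).
\end{equation}
The support of $U_x$ contains $O(h(x_{-1}))$ flights, and on each of them $U_x$ is H\"older. A similar statement holds for $V_x$. So \eqref{close} and (P4) give, for paths agreeing when $|i|\le N$ and for $0<\ve\le1$,
\begin{equation}\label{UV}
\begin{gathered}
|U_x-U_y|_{L^1}\le Ch(x_{-1})\theta^N,\qquad|V_x-V_y|_{L^1}\le Ch(x_0)\theta^N,\\
|U_x(\cdot+\ve)-U_x|_{L^1}\le Ch(x_{-1})\ve^\alpha ,
\end{gathered}
\end{equation}
where $N\ge1$ in the first estimate.

\medskip\noindent\emph{Step 2. The Laplace transform.} Let a hat denote the Laplace transform, and put
\[
A_s(x)=e^{s\psi(x)}\hat U_x(s),\quad D_s(x)=e^{-s\psi(x)}\hat V_x(s),\quad
E_{s,n}(x)=e^{-s\bar r_n(x)}\prod_{i<n}1_{\A_0}(x_i).
\]
For $\Re s>-\gamma$ we have $\hat\rho(s)=\sum_n\int A_sE_{s,n}\,D_s\circ\sigma^n\,dm$. Let $\bar A_s$ be the conditional expectation of $A_s$ given $x^+$. By (P2), \eqref{tail} and \eqref{UV}, it is analytic in the strip with values in $\B$, and has norm $O(1+|s|)$.

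Let $D_s^{(j)}(x)$ be the value of $D_s$ after the coordinates below $-j$ are replaced by a reference past. Put $D_s^{(-1)}=0$. Then
\[
|D_s-D_s^{(j)}|\le C(1+|s|)\theta^je^{\gamma'h(x_0)},
\]
and $D_s^{(j)}\circ\sigma^j$ depends only on the future. Telescope $D_s^{(n)}$ in the $n$th term and use the duality between $\Lp_s$ and $\sigma$. We obtain
\begin{equation}\label{laplace}
\hat\rho(s)=\ell_s\big((I-\Lp_s)^{-1}\bar A_s\big)+\sum_{n\ge0}\int A_sE_{s,n}\,(D_s-D_s^{(n)})\circ\sigma^n\,dm,
\end{equation}
where
\[
\ell_s(\phi)=\sum_{j\ge0}\int\phi\,E_{s,j}\,(D_s^{(j)}-D_s^{(j-1)})\circ\sigma^j\,dm .
\]
In both series the terms are $O((1+|s|)\theta^{n/2})$, respectively $O((1+|s|)\theta^{j/2}|\phi|_\infty)$. By Proposition~\ref{resolvent}, $\hat\rho$ continues to the strip with no pole other than $-\gamma$. After increasing $K$, it is $O(|s|^K)$ at infinity.

\medskip\noindent\emph{Step 3. Inversion.} We first show that, for $\beta<\gamma$ close to $\gamma$,
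\begin{equation}\label{modulus}
|\rho(t+\ve)-\rho(t)|\le C_\beta\ve^\alpha e^{-\beta t}.
\end{equation}
In \eqref{renewal}, the difference of the $n$th integrands is $O(h(x_{-1})\ve^\alpha)$ by \eqref{UV}. It vanishes unless $|t-r_n(x)|\le h(x_{-1})+h(x_n)+1$. The indicator of this event is at most
\[
e^{\beta(r_n-t)+|\beta|(h(x_{-1})+h(x_n)+1)}.
\]
Now \eqref{tail} and $\sum_n|\Lp^n_{-\beta}1|_\infty<\infty$ give \eqref{modulus}.

Convolve $\rho$ with a smooth probability density on $[0,1]$, rescaled to $[0,\ve]$. Invert the Laplace transform along $\Re s=-\gamma+\delta$ and move the contour to $\Re s=-\gamma-\delta$. The residue of $e^{st}\hat\rho(s)$ is $e^{-\gamma t}P(t)$, where $P$ is a polynomial of bounded degree whose coefficients are bounded bilinear forms in $f,g$. Together with \eqref{modulus} we get, for $t\ge1$,
\[
|\rho(t)-e^{-\gamma t}P(t)|\le C\ve^{-K-1}e^{-(\gamma+\delta)t}+C_\beta\ve^\alpha e^{-\beta t}.
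\]
Take $\ve=e^{-\delta t/(2K+2)}$, and then $\beta$ close enough to $\gamma$. This proves \eqref{expansion}, with a smaller $\delta$.

For $f=g=1$ the polynomial is nonzero, by the definition of $\gamma$. In particular a dominant component exists. Let $d$ be the degree of this polynomial. Since $|\rho_{f,g}|\le|f|_\infty|g|_\infty\rho_{1,1}$, no polynomial $P$ has larger degree. If there is only one dominant component, as when the graph has one vertex, then \eqref{laplace} and Proposition~\ref{resolvent} show that $d=0$ and that $B_0$ has rank one.

\medskip\noindent\emph{Step 4. The limit.} Let $f>0$. Then $B_d(f,1)\ge B_d(1,1)\inf f>0$, so $\mu^f_t(g)\to B_d(f,g)/B_d(f,1)$. Since $\Omega$ is compact, $\mu_t^f$ converges weakly. It remains to identify the limit.

Let $\phi\ne0$ be the leading Laurent coefficient of $(I-\Lp_s)^{-1}\bar A_s$ at $-\gamma$. Then $\Lp_{-\gamma}\phi=\phi$. Letting $s\downarrow-\gamma$ in the Neumann series shows that $\phi\ge0$. The measures $\sigma^n_*(\phi E_{-\gamma,n}m)$, restricted to the coordinates $i\ge-n$, are therefore consistent. They define a finite measure $\bar\eta$ on $\Sigma$ with future marginal $\phi\,m$ and with $\sigma_*(E_{-\gamma,1}\bar\eta)=\bar\eta$.

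Put $\eta=e^{\gamma\psi}\bar\eta$. Then
\begin{equation}\label{flux}
\sigma_*\big(1_{\A_0}(x_0)e^{\gamma r}\eta\big)=\eta,\qquad
\ell_{-\gamma}(\phi)=\int\!\!\int_0^{t^+(x)}e^{\gamma t}g(\Phi_t\pi x)\,dt\,d\eta(x).
\end{equation}
The last expression is positive for $g=1$, because $t^+>0$. It is therefore the leading coefficient in \eqref{laplace}. So $\mu^f_\infty$ is the normalized projection of the measure $e^{\gamma t}dt\,d\eta$ on $\{0\le t<t^+(x)\}$.

Flowing upward for a time $u$ multiplies the density $e^{\gamma t}$ by $e^{-\gamma u}$. By the first identity in \eqref{flux}, the flux through the roof over the surviving edges equals the flux $\eta$ through the base. Hence the flow with escape multiplies this measure by $e^{-\gamma u}$, which is conditional invariance.
\end{proof}

\section{Applications}\label{appl}

\subsection{Counting along Unstable Curves}

We must estimate orbit segments that are required to survive during only part of their length. For $\beta\in\mathbb R$ and an interval $O\subset\mathbb Z$, possibly empty, put
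\[
\omega_n(p)=J_n(p)^{-1}\prod_{j\in O\cap[0,n)}\big(1_{M^1}e^{\beta\tau}\big)(T^jp).
\]
For $E\subset M$, let $Z_n(E)$ be the supremum of $\sum_{p\in E'}\omega_n(p)$ over subsets $E'\subset E$ whose points have distinct itineraries at times $0,\dots,n-1$. Let $Z_n=\sup_WZ_n(W)$, the supremum over unstable curves.

The points of $W$ with a given itinerary form an arc, and $T^n$ maps this arc onto an unstable curve. Grouping points by their first $n$ cells therefore gives
\begin{equation}\label{submult}
Z_{n+k}(E\cap W)\le C\,Z_n(E\cap W)\,\sup_{W'}Z_k(T^nE\cap W'),
\end{equation}
where $O$ is shifted in the last factor. The image curves have bounded length. So, foliating $M$ by unstable segments,
\begin{equation}\label{fubini}
\int_E\omega_nJ_n\,d\mu\le C\sup_WZ_n(E\cap W).
\end{equation}

\begin{lemma}\label{short}
Let $\beta<\chi$. There are $C,c_1,\eta>0$ such that, for all $O$, $n$ and $W$,
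\[
Z_n\big(\{p\in W:d(p,\cS)\le e^{-n/c_1}\}\big)\le Ce^{-\eta n}.
\]
\end{lemma}

\begin{proof}
It suffices to bound $Z_n(W)$ for large $n$ when $|W|\le Ce^{-n/c_1}$. The definition of $\chi$ on $O$, and (B1) outside $O$, give $\omega_n\le Ce^{-2\eta n}$ for some $\eta\in(0,1)$. There are at most $C^n$ itineraries. So for large $D$, the points with $J_n\ge D^n$ contribute at most $e^{-n}$. We count the itineraries of the other points.

Let $V$ be an unstable curve in a cell and let $p\in V$. By (B1) and the concavity of the cosine,
\[
|V|\ge c\int_{TV}\cos\vf\ge c\,|TV|\cos\vf(Tp).
\]
Iterate this inequality. If $J_n(p)<D^n$, the arc of $W$ sharing the first $j\le n$ cells of $p$ has $j$th image of length at most $C^nD^n|W|$. For small $c_1$ this is at most $e^{-n}$.

By (B2), a curve shorter than $\delta_N$ has at most $CN$ pieces on which $T^N$ is smooth. Each piece is cut at most $C$ more times per step by $\cS$. So the curve carries at most $CN^2$ itineraries of length $N$. Once $e^{-n}<\delta_N$, the number of itineraries in question is at most $(CN^2)^{n/N+1}$. For a large fixed $N$ this is $O(e^{\eta n})$.
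\end{proof}

\begin{lemma}\label{pressure}
Assume (H) and let $\beta=\gamma$. For every $\ve>0$, $Z_n\le C_\ve e^{\ve n}$, uniformly in $O$.
\end{lemma}

\begin{proof}
By \eqref{submult} it suffices to treat $O=\mathbb Z$ and $O=\emptyset$. The second case is the first for the empty hole, which satisfies (H) with $\gamma=0$. So let $O=\mathbb Z$.

By \eqref{submult}, $\lim\frac1n\log Z_n$ exists. Suppose it is positive at $\beta=\gamma$. Changing $\beta$ changes it at a rate between $\tau_{\min}$ and $\tau_{\max}$, so it vanishes at some $\beta<\gamma$. For this $\beta$ we have $c\le Z_n\le e^{o(n)}$.

Fix $\ve>0$, and put $l=\lfloor\ve n\rfloor$ and $\varrho=e^{-l/c_1}$. Choose a set $E'$ in an unstable curve that realizes at least half of $Z_{n+l}$. By \eqref{submult} and Lemma~\ref{short}, the points of $E'$ that come within $\varrho$ of $\cS$ at some time $j\le n$ contribute at most $e^{o(n)-\eta l}$, which tends to $0$. Group the remaining points by their first $n$ cells. We obtain a set $E''$ of points with distinct itineraries, which stay $\varrho$ away from $\cS$ at times $0,\dots,n$, and with $\sum_{E''}\omega_n\ge e^{-o(n)}$.

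Let $p\in E''$. Pull back a stable curve through $T^np$, trimming it at each step to the $\varrho$-ball about the orbit. This gives a stable curve through $p$ of length $c\varrho$ whose images up to time $n$ are stable curves. Through each of its points draw an unstable segment of fixed direction and length $c\varrho/J_n(p)$.

If $c$ is small, (B1) and (B4) show inductively that the $j$th iterates of all these points are within $\frac12\varrho\lambda^{-\min(j,n-j)}$ of $T^jp$. They therefore share the itinerary of $p$. They fill a set of $\mu$-measure at least $c\varrho^3/J_n(p)$, and on it $\tau_n=\tau_n(p)+O(1)$ by \eqref{action}. Summing over $E''$,
\[
\int_{M^n}e^{\beta\tau_n}\,d\mu\ge e^{-3\ve n/c_1-o(n)}.
\]
But \eqref{sum}, applied between $\beta$ and $\gamma$, shows that the left side decays exponentially. For small $\ve$ this is a contradiction.
\end{proof}

\subsection{Holes of Arbitrary Size}

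Let $p$ be a point whose orbit avoids $\cS$. Define $k(p)$ as the least $k\ge0$ such that the points sharing the itinerary of $p$ at times $|j|\le k$ are all at distance at least $\lambda^{-k/2}$ from $\cS$. By (B1), $k(p)$ is finite and
\begin{equation}\label{depth}
\lambda^{-k(p)/2}\le d(p,\cS)\le C\lambda^{-k(p)/2}.
\end{equation}
The point of this definition is that $k(p)$ is determined by the itinerary at times $|j|\le k(p)$. For a large integer $k_*$, let
\[
\Lambda=\{p:\ k(T^jp)\le k_*+|j|\text{ for all }j\in\mathbb Z\}.
\]

\begin{lemma}\label{gap}
Assume (H). For large $k_*$ there is $\eta'>0$ such that the sets $N_n=\{p:T^jp\notin\Lambda\text{ for }0\le j\le n\}$ satisfy
\[
\mu(N_n)+\int_{N_n\cap M^n}e^{\gamma\tau_n}\,d\mu\le Ce^{-\eta'n}.
\]
\end{lemma}

\begin{proof}
Let $p\in N_n$ have an itinerary, and write $k_j=k(T^jp)$. The intervals $[j-k_j,j+k_j]$ with $k_j>k_*$ cover $[0,n]$. By the Vitali covering lemma, there is a finite disjoint subfamily, each member meeting $[0,n]$, for which $K=\sum k_j\ge n/9$. It has at most $K/k_*$ members. They lie in $[-2K,n+2K]$, a range of length at most $13K$. Given $\ve>0$, the number of possible families with a given $K$ is at most $Ce^{\ve K}$ when $k_*$ is large.

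Fix such a family, and put $c_2=\min\{1,\frac14c_1\log\lambda\}$. By \eqref{depth}, for large $k_*$, Lemma~\ref{short} applies to the $\lfloor c_2k_j\rfloor$ steps that follow the center $j$ of each member. These stretches of time are disjoint. Lemma~\ref{pressure} applies to the stretches between them.

Start at time $-2K$, using the invariance of $\mu$. Take $\beta=\gamma$, and require survival at the times in $[0,n)$, or at no time for the estimate of $\mu(N_n)$. By \eqref{fubini} and \eqref{submult}, the points with this family contribute at most
\[
C_\ve^{2K/k_*+1}\,e^{13\ve K}\,e^{-\eta c_2K},
\]
where $C_\ve$ does not depend on $k_*$. Choose $\ve=\eta c_2/30$, and then $k_*$ large. Summing over families and over $K\ge n/9$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exists}]
\emph{Step 1. Splicing.} Call the itinerary of $p\in\Lambda$ at times $|j|\le k_*$ its \emph{vertex}. There are finitely many vertices.

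Let $p,p'\in\Lambda$ have the same vertex, so that $d(p,p')\le C\lambda^{-k_*}$. By \eqref{depth} and (B3), their local stable and unstable manifolds have size $c\lambda^{-k_*/2}$. For large $k_*$, the unstable manifold of $p$ therefore meets the stable manifold of $p'$ at a point $p''$. Its itinerary agrees with that of $p$ at times $j\le k_*$, and with that of $p'$ at times $j\ge-k_*$.

For $j\ge0$ we have $k(T^jp')\le k_*+j$, so this number depends only on the itinerary at times $\ge-k_*$. Hence $k(T^jp'')=k(T^jp')$ for $j\ge0$. Likewise $k(T^jp'')=k(T^jp)$ for $j\le0$. Thus $p''\in\Lambda$.

For a point of $\Lambda$ and $n>0$, the conditions for its $n$th iterate to lie in $\Lambda$ hold automatically at negative times. So $p''$ returns to $\Lambda$ at the same positive times as $p'$. Symmetrically, it returns at the same negative times as $p$.

\medskip\noindent\emph{Step 2. The graph.} If $p\in\Lambda$ first returns at time $R$, its \emph{edge} is its itinerary at times $-k_*,\dots,R+k_*$. The edge goes from the vertex of $p$ to that of $T^Rp$. It determines $k(T^jp)$ for $0\le j\le R$, and
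\begin{equation}\label{margin}
d(T^jp,\cS)\ge\lambda^{-(k_*+\min(j,R-j))/2}\qquad(0\le j\le R).
\end{equation}
Let $\A$ be the set of edges that occur with positive $\mu$-measure.

By repeated splicing, every finite path is realized by a point of $\Lambda$. For a bi-infinite path $x$, the points realizing longer and longer central segments converge, together with each of their iterates, by (B1). By \eqref{margin} the limit $\pi x$ has the itinerary prescribed by $x$. The edges determine the numbers $k(T^j\pi x)$, so the orbit visits $\Lambda$ exactly at the junctions of the edges. Thus $\pi$ is injective and conjugates $\sigma$ to the first return map.

By Lemma~\ref{gap} and recurrence, almost every orbit visits $\Lambda$ infinitely often in both directions. So $\pi\Sigma$ has full measure in $\Lambda$. Let $m$ be the normalized pullback of $\mu|_\Lambda$. Its suspension is isomorphic to $(\Omega,\fm)$.

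\medskip\noindent\emph{Step 3. Properties (P1) and (P2).} The arcs in (P1) are provided by splicing. Pulling back the unstable arc of $\sigma^nx,\sigma^ny$ gives that of $x,y$, and stable arcs map forward in the same way.

Along an arc, under $j$ steps in the contracting direction, distances are $O(\lambda^{-k_*-j})$ while $\cos\vf\ge c\lambda^{-(k_*+j)/2}$. So the product in (B4) is bounded, and the distortion along arcs is bounded. Any two points of $\pi[w]$ are joined by two such arcs, so $J_{R(w)}$ is constant on $\pi[w]$ up to a bounded factor. This defines $|w|$. The stable Jacobian is $\asymp|w|$ because $T$ preserves $\mu$, the cones are uniformly transverse, and $\cos\vf\ge c$ on $\Lambda$. This proves (P1).

Let $F(x)=\log J^sT^{R(x_0)}(\pi x)$, and suppose $x_i=y_i$ for $|i|\le N$. For $0\le j\le R=R(x_0)$, the points $T^j\pi x$ and $T^j\pi y$ share their itineraries up to radius $k_*+N+\min(j,R-j)$. So (B1), (B4) and \eqref{margin} give $|F(x)-F(y)|\le C\theta^N$.

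By (B5), the law of the past given $x^+$ is the normalized restriction to $\pi(\Sigma^-_v\times\{x^+\})$ of arclength weighted by
\[
\exp\sum_{n\ge0}\big[F(\sigma^nx)-F(\sigma^n(o^-,x^+))\big].
\]
Replace $x^+$ by a future $y^+$ sharing $N$ edges with it. Splitting the sum at $N/2$ shows that the weight changes by a factor $e^{O(\theta^{N/2})}$. The logarithm of the holonomy Jacobian is, up to sign,
\[
\sum_{n\ge1}\big[F(\sigma^{-n}(x^-,x^+))-F(\sigma^{-n}(x^-,y^+))\big]=O(\theta^N).
\]
This proves the ratio bound. It also shows that the sets $\pi(\Sigma^-_v\times\{x^+\})$ have length $\asymp1$. A past cylinder $w$ in such a set is the image of another such set under $T^{R(w)}$. Its conditional probability is therefore $\asymp|w|$, which completes (P2).

\medskip\noindent\emph{Step 4. Properties (P3)--(P5).} Edges are words in a finite alphabet and $\pi$ is injective, which gives (P3). A cell determines which lifts to the plane of the components of $H$ its flights meet. The endpoints of a chord of a convex domain with positive curvature depend $\frac12$-H\"older continuously on the line. This gives (P4).

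Finally, suppose a trajectory meets neither $H$ nor $\Lambda$ during $[0,t]$. Its first collision lies in $N_n\cap M^n$ for some $n$ with $\tau_n\ge t-2\tau_{\max}$. By Lemma~\ref{gap}, such trajectories have measure at most
\[
Ce^{-\gamma t}\sum_{n\ge t/\tau_{\max}-2}e^{-\eta'n},
\]
which is (P5).
\end{proof}

\subsection{Small Holes}

\begin{proof}[Proof of Theorem~\ref{small}]
We apply Proposition~\ref{tower} to a tower with one vertex, using two results of \cite{DWY1}.

First, by \cite[Theorems 1 and 4]{DWY1}, the escape rate of $\mu$ under the collision map exists and tends to $0$ as $H$ shrinks to $q_0$. By \eqref{sum}, $\gamma\to0$ as well. Since $\chi\ge\log\lambda/\tau_{\max}$, (H) holds for small holes.

Second, by \cite[Proposition 2.2]{DWY1}, $T$ has a generalized horseshoe in the sense of \cite{Y} which respects the hole. Its return times have tails $C\theta_0^n$, with $\theta_0<1$ independent of the hole. It is a product of homogeneous local stable and unstable manifolds, and its intersections with the unstable leaves have length bounded below.

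Code this horseshoe by the full shift on its branches. Let $m$ be the natural extension of the absolutely continuous invariant measure of the quotient return map. By \cite[Sections 2 and 3]{Y}, $m$ satisfies (P2), and its suspension projects to an SRB measure, which is $\fm$. Property (P1) is the Markov property together with bounded distortion on homogeneous manifolds.

For (P3), the branches are disjoint, so $\pi$ distinguishes futures. Also, the $n$th image of an unstable leaf has total length at most $C^n$. The branches with $R=n$ occupy disjoint subsets of this image, each of length at least $c$. So there are at most $C^n$ of them.

For (P4), note that no flight passes close to two lifts of $q_0$. Otherwise there would be a periodic line making only tangential collisions. So nearby flights that meet $H$ meet the same lift, and the H\"older estimate holds as before.

Property (P5) holds with any $\gamma'<|\log\theta_0|/\tau_{\max}$, and such a number exceeds $\gamma$ when the hole is small. Thus $d=0$ and $B_0$ has rank one. So $B_0(f,g)/B_0(f,1)$ does not depend on $f$, and the two estimates follow from \eqref{expansion}.
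\end{proof}

\section{Equilibrium Principle}\label{eq}

\begin{proof}[Proof of Theorem~\ref{equil}]
Use the tower of Proposition~\ref{exists}. Let $\cC$ be a dominant component, with Gibbs measure $\nu$. By \eqref{tail}, $\int r\,d\nu<\infty$. The normalized suspension of $\nu$ projects injectively to an ergodic measure $\nu_H$, whose trajectories never meet $H$.

By \eqref{moment} and \eqref{gibbs}, $\log|x_0|$ is $\nu$-integrable and the partition into edges has finite entropy. Let $w_n$ be the first $n$ edges of a typical path. The Shannon--McMillan--Breiman theorem and \eqref{gibbs} give
\[
h_\nu(\sigma)=\lim_{n\to\infty}\frac1n\log\frac1{|w_n|}-\gamma\int r\,d\nu
=\big(\lambda^+(\nu_H)-\gamma\big)\int r\,d\nu .
\]
By Abramov's formula, $h(\nu_H)=\lambda^+(\nu_H)-\gamma$.

For the decay of correlations, repeat Steps 1--3 of Section~\ref{asymp} on the paths in $\cC$, with $\nu$ in place of $m$ and with no hole. The transfer operator is then $\cP_s$, whose resolvent was estimated in the proof of Proposition~\ref{resolvent}. The roof has an exponential moment under $\nu$ by \eqref{tail} and \eqref{gibbs}. The pole is at $0$, it is simple, and its residue has rank one. So the correlations converge exponentially fast to a bilinear form of rank one. Taking $f=1$ and then $g=1$ identifies this form as $\nu_H(f)\nu_H(g)$.
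\end{proof}

\end{document}
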